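\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\texttt{a}}
\newcommand{\lb}{\texttt{b}}
\newcommand{\lA}{\texttt{A}}
\newcommand{\lB}{\texttt{B}}
\newcommand{\lF}{\texttt{F}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\nq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sG}{\mathsf G}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hd}{\hat\delta}
\DeclareMathOperator{\wt}{wt}
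\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\re}{Re}

\title{The crossover from critical Liouville quantum gravity to the continuum random tree in Fortuin--Kasteleyn planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the volume at which the infinite critical Fortuin--Kasteleyn planar map with parameter $q>4$ turns into a tree. As $q\downarrow4$, this volume is $\xi\sim\frac1{16}\exp(4\pi^2/\sqrt{q-4})$. At volumes $N\ll\xi$, the map converges to critical Liouville quantum gravity in the mating of trees sense. At volumes $N\gg\xi$, its $2$-connected blocks shrink to points of a continuum random tree. At volume $\xi$ we obtain a new scaling limit, which interpolates between the two and is described explicitly by the Lambert function. This confirms, for these maps, the crossover that David predicted at the $\mathbf c=1$ barrier. The proof rests on an exact solution of the hamburger-cheeseburger model.
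\end{abstract}

\tableofcontents

\section{Introduction}

Random planar maps weighted by a critical statistical mechanics model of central charge $\mathbf c\le1$ are discrete versions of Liouville quantum gravity (LQG) surfaces. The value $\mathbf c=1$ corresponds to critical LQG. Beyond it the maps are expected to collapse to trees, a phenomenon known as the $\mathbf c=1$ barrier. This paper describes how the collapse takes place for the Fortuin--Kasteleyn (FK) model, which reaches the barrier at $q=4$.

For a planar map $M$ and a spanning subgraph $G$, let $\ell(M,G)$ be the number of loops separating the clusters of $G$ from those of its dual.

\begin{definition}
The \textbf{critical $q$-FK planar map} with $n$ edges is the rooted pair $(M,G)$ with law proportional to $\sqrt q^{\,\ell(M,G)}$. The \textbf{infinite $q$-FK planar map} is its local limit as $n\to\infty$ \cite{She16,Che17}.
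\end{definition}

Sheffield's bijection \cite{She16} encodes the infinite map by a two-sided walk $(H,C)$ in $\mathbb Z^2$. The coordinate $H$ is the contour function of a spanning tree $T$ of $M$. We write $V(t)$ for the vertex visited at time $t$, and $o=V(0)$. Convergence of this walk is called convergence in the \textbf{mating of trees} sense \cite{DMS21}. The sum $S=H+C$ is a simple random walk for every $q$, so the phase transition is carried by the \textbf{discrepancy} $D=H-C$.

For fixed $q<4$, Sheffield proved that $(S,D)$ rescales to a planar Brownian motion. For $q=4$, Da Silva, Hu, Powell and Wong \cite{DHPW25} proved the same with $D_N$ normalized by $2\pi\sqrt N/\log N$. Their limit is the one that encodes critical LQG decorated by CLE$_4$ \cite{AHPS23}. For fixed $q>4$, Feng \cite{Fen23} proved that the map converges to the infinite continuum random tree (CRT) in the local Gromov--Hausdorff--Prokhorov (GHP) topology. Recent preprints \cite{Ope26} give metric scaling limits of the finite maps in all three cases, again for fixed $q$.

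These results leave open how the surface becomes a tree. David \cite{Dav97} proposed an answer on renormalization group grounds, for $\mathbf c>1$ and also for Potts models with $q>4$. For FK maps it reads as follows.

\begin{conjecture}\label{conj}
For $q$ slightly above $4$, the map behaves as it does at $q=4$ up to a volume $\exp(\mathrm{const}/\sqrt{q-4})$, and behaves as a tree beyond this volume.
\end{conjecture}

We find this volume exactly, together with the scaling limit at it. For $q>4$ put
\begin{equation}\label{eq:param}
\sqrt q=2\cosh\lambda,\qquad \beta=\frac\lambda\pi,\qquad \tau=\tanh\frac\lambda2,\qquad \xi=\frac1{16}e^{2\pi/\beta},
\end{equation}
with $\lambda>0$. Then $\xi\sim\frac1{16}\exp(4\pi^2/\sqrt{q-4})$ as $q\downarrow4$. Up to a constant, this is the fourth power of the correlation length of the same model on $\mathbb Z^2$ \cite{DGHMT21}. Our main result is the following.

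\begin{theorem}\label{thm:walk}
Let $q\downarrow4$ and $N\to\infty$ simultaneously. In each case below, the process $(S_{Nt}/\sqrt N,\,D_{Nt}/d_N)_{t\in\mathbb R}$ converges in law for the local uniform topology.
\begin{itemize}
\item[(a)] If $N/\xi\to0$ and $d_N=\sqrt N\,\tau\tan\big(\frac\beta4\log\frac\xi N\big)$, the limit is a standard planar Brownian motion.
\item[(b)] If $N=\xi$ and $d_N=\tau^2\sqrt\xi/\pi$, the limit is the process $(\mathsf S,\mathsf D)$ of Definition~\ref{def:limit}.
\item[(c)] If $N/\xi\to\infty$ and $d_N=\tau^2(4\xi N)^{1/4}/\pi$, the limit is $(\mathsf S,\mathsf Z)$. Here $\mathsf S$ is a standard Brownian motion, and $\mathsf Z$ is Brownian motion indexed by the CRT that $\mathsf S$ encodes.
\end{itemize}
\end{theorem}

Thus maps with $q>4$ converge to critical LQG, in the sense of \cite{DHPW25}, precisely when $N/\xi\to0$. If $\beta\log N\to0$, then $d_N\sim2\pi\sqrt N/\log N$, which is the normalization at $q=4$.

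The new process $(\mathsf S,\mathsf D)$ is built from L\'evy processes with the exponent
\begin{equation}\label{eq:Psi}
\Psi(\mu,\delta)=\kappa\sqrt{\delta^2+e^{2\kappa}}+\delta\arcsinh(\delta e^{-\kappa}),\qquad \kappa=W(\sqrt{2\mu}),
\end{equation}
where $W$ is the Lambert function, the inverse of $\kappa\mapsto\kappa e^\kappa$. It connects the other two limits. Indeed, Theorem~\ref{thm:walk} and a diagonal argument show that $(\mathsf S_{xt}/\sqrt x,\,2\mathsf D_{xt}/(\sqrt x\log\frac1x))$ tends to planar Brownian motion as $x\to0$, and that $(\mathsf S_{xt}/\sqrt x,\,\mathsf D_{xt}/(4x)^{1/4})$ tends to $(\mathsf S,\mathsf Z)$ as $x\to\infty$.

The same threshold governs the bottlenecks of the map. The root lies in a nested sequence of \textbf{filled bubbles}. Each is a finite submap attached to the rest of $M$ at a single vertex, its \textbf{pinch point}. The $k$-th filled bubble is encoded by a time interval $I_k$, and we call its pinch point $p_k$ (see Section~\ref{sec:words}). Let $\mathcal P=\{0\}\cup\{|I_k|:k\ge1\}$ be the set of volumes.

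\begin{theorem}\label{thm:pinch}
In the three cases of Theorem~\ref{thm:walk}, the set $\mathcal P/N$ converges in law, for the Fell topology on closed subsets of $[0,\infty)$, to:
\begin{itemize}
\item[(a)] the set $\{0\}$;
\item[(b)] the range of a random walk from $0$ whose steps have Laplace transform
\[
\mu\longmapsto\Big(1+\Big(\frac12-\frac2{\pi^2}\Big)W(\sqrt{2\mu})\Big)^{-1};
\]
\item[(c)] the closed range of a $\frac12$-stable subordinator.
\end{itemize}
In case (c), moreover, for every $t_0>0$,
\[
N^{-1/2}\max\{d_T(V(s),V(t)):|s|,|t|\le t_0N,\ V(s),V(t)\text{ in one $2$-connected block}\}\to0
\]
in probability.
\end{theorem}

Since $T$ rescales to the CRT in all three cases, the last statement says that above $\xi$ the whole map is arranged along a CRT. For graph distances we prove a version of Feng's theorem that is uniform near $q=4$. Let $\fa=\E d_T(o,p_1)/\E d_M(o,p_1)$, and let $\deg$ be the measure giving each vertex its degree.

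\begin{theorem}\label{thm:GHP}
If $q\downarrow4$ and $N\ge\xi^9$, then $(M,\fa d_M/\sqrt N,\deg/N,o)$ converges in law, for the local GHP topology, to the infinite CRT encoded by $\mathsf S/2$.
\end{theorem}

\begin{remark}
The threshold is sharp in Theorems~\ref{thm:walk} and~\ref{thm:pinch}, and these are the senses in which we prove Conjecture~\ref{conj}. We do not obtain a scaling limit of the graph metric in cases (a) and (b). We expect that $N/\xi\to\infty$ suffices in Theorem~\ref{thm:GHP}, but do not prove it.
\end{remark}

\begin{remark}
Self-dual FK maps are equivalent to a fully packed $O(n)$ model with $n=\sqrt q$. Eynard and Kristjansen \cite{EK96} solved the $O(n)$ matrix model with theta functions and found the tree exponent $\gamma_{\mathrm{str}}=\frac12$ for $n>2$; see also \cite{DK97}. Our Theorem~\ref{thm:exact} is a solution of the same kind, which we prove directly from the words. For rigorous exact solutions with $q\le4$ see \cite{DHPW25,BD25}, and for a related theta function parametrization see \cite{EZ23}. The two decompositions of words in Section~\ref{sec:gf} are the reduced walk of \cite{BLR17} and the forward exploration of \cite{DHPW25}. The law of large numbers along pinch points in Section~\ref{sec:GHP} is the method of \cite{Fen23}.
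\end{remark}

In Section~\ref{sec:words} we recall the bijection and derive a functional equation. We solve it in Section~\ref{sec:exact}, and expand the solution near $q=4$ in Section~\ref{sec:asym}. Sections~\ref{sec:walk}, \ref{sec:pinch} and~\ref{sec:GHP} prove the three theorems in turn.

\section{Hamburger-cheeseburger words}\label{sec:words}

\subsection{The bijection and pinch points}

Define $p$ by $\sqrt q=2p/(1-p)$, so that $\tau^2=2p-1$. Let $(X_n)_{n\in\mathbb Z}$ be i.i.d.\ letters with
\[
\P(\la)=\P(\lb)=\tfrac14,\qquad \P(\lA)=\P(\lB)=\tfrac{1-p}4,\qquad \P(\lF)=\tfrac p2,
\]
and write $X(s,t)=X_s\cdots X_t$. The letters $\la,\lb$ put a hamburger or a cheeseburger on top of a stack. The orders $\lA,\lB$ remove the topmost burger of the corresponding type, and $\lF$ removes the topmost burger. An order is \textbf{matched} with the burger it removes. Almost surely every letter is matched \cite{She16}.

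We set $H_0=0$ and let $H_{n+1}-H_n$ be $1$ if $X_n=\la$, $-1$ if $X_n$ removes a hamburger, and $0$ otherwise. The walk $C$ counts cheeseburgers in the same way. Both are interpolated linearly. A finite word, or the interval that carries it, is \textbf{reducible} if all its letters are matched within it.

We use the following properties of the bijection \cite{She16,Che17}, in the form given in \cite[Sections 2--4]{Fen23}.
\begin{itemize}
\item Matched pairs correspond to the edges of $M$. Those containing a hamburger form the one-ended tree $T$, and $d_T(V(s),V(t))=H_s+H_t-2\min_{[s,t]}H$ for $s\le t$.
\item The degree of a vertex $x$ is the number of $t\in\mathbb Z$ with $V(t)=x$.
\item A reducible interval $[s,t]$ encodes a submap that meets the rest of $M$ only at $V(s)=V(t+1)$.
\end{itemize}

A nonempty reducible word is \textbf{primitive} if it is not the concatenation of two nonempty reducible words. The intersection of two reducible intervals is closed under the matching, hence reducible. So primitive intervals are nested or disjoint, and a primitive interval extends past both ends of any smaller one inside it.

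Let $I_1\subset I_2\subset\cdots$ be the primitive intervals containing $\{-1,0\}$, with $I_0=\emptyset$, and $|I_k|=\infty$ if $I_k$ does not exist. Put $p_0=o$ and $p_k=V(\min I_k)$. For $0<z<1$ let
\[
R(z)=\sum_{n\ge0}\P(X(1,n)\text{ is reducible})\,z^n .
\]

\begin{lemma}\label{lem:renewal}
Delete $X(I_{k-1})$ from $X(I_k)$ and mark the resulting gap. The marked words so obtained are i.i.d., and
\begin{equation}\label{eq:renewal}
\sum_{k\ge0}\E z^{|I_k|}=\frac1{1-\E z^{|I_1|}}=\frac{(zR)'}{R^2}.
\end{equation}
\end{lemma}

\begin{proof}
The event $\{I_k=[s,t]\}$ depends only on $X(s,t)$. On this event, deleting $X(s,t)$ leaves an independent i.i.d.\ word and changes no other match. It turns $I_{k+1},I_{k+2},\dots$ into the filled bubbles of the new word. This proves the first claim.

If $\Pi$ is the generating function of primitive words, then $R=1/(1-\Pi)$. A primitive word of length $n$ can cover $\{-1,0\}$ in $n-1$ ways. So the sum equals $1+z\Pi'-\Pi=(zR)'/R^2$.
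\end{proof}

\subsection{Generating functions}\label{sec:gf}

For a finite word $w$, let $\wt(w)$ be $z^{|w|}$ times its probability. Let $f(w)$ be the number of $\lF$'s not matched within $w$. Let $h(w)$ be the number of $\lA$'s, plus the number of $\lF$'s matched within $w$ to an $\la$, minus the number of $\la$'s. Define $c(w)$ likewise for cheeseburgers. Along $w$, the walk $S$ changes by $-(h+c+f)$, and $D$ changes by $c-h$ up to an error of at most $f$.

Call $w$ \textbf{closed} if $f(w)=0$, and \textbf{bare} if its only unmatched letters are $\lA$'s and $\lB$'s. Put
\[
Q(u,v)=\sum_{w\text{ bare}}\wt(w)u^{h(w)}v^{c(w)} .
\]
This function is symmetric, and $Q(0,0)=R$.

An \textbf{$h$-atom} is one of the words $\la$, $\lA$, or $\lb w\lF$ with $w$ bare and $c(w)=0$. It has $h\ge-1$ and $c=0$. Exchanging the two types gives the \textbf{$c$-atoms}. A closed word factors uniquely into atoms: read it from the right, and extend each $\lF$ back to its match. The generating function of $h$-atoms is $(1+K(u))/2$, where
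\begin{equation}\label{eq:K}
K(u)=-1+\frac z{2u}+\frac{z(1-p)}2u+\frac{pz^2}4Q(u,0).
\end{equation}
Hence closed words have generating function $1/\cA$, where $\cA=-\frac12(K(u)+K(v))$. Their total weight is finite, so $K(1)<0$.

A nonempty bare word is an atom followed by a bare word. The only restriction is that a single burger cannot be put in front of a bare word with no unmatched order of its type. Therefore
\begin{equation}\label{eq:kernel}
\cA\,Q(u,v)=1-\frac z4\Big(\frac{Q(0,v)}u+\frac{Q(u,0)}v\Big),\qquad 0<|u|,|v|\le1.
\end{equation}

Now cut an arbitrary word after each unmatched $\lF$. This writes it uniquely as a sequence of \textbf{segments}, each a bare word followed by $\lF$, and a final closed word. Take
\[
u=e^{i(\alpha+\delta)},\qquad v=e^{i(\alpha-\delta)},\qquad \cB=1-\tfrac12pz\,e^{i\alpha}Q(u,v).
\]
Then $1-\cB$ is the generating function of segments, and
\begin{equation}\label{eq:all}
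\sum_w\wt(w)e^{i\alpha(h+c+f)+i\delta(h-c)}=\frac1{\cA\cB}.
\end{equation}
Eliminating $Q$ with \eqref{eq:kernel} and \eqref{eq:K} gives
\begin{equation}\label{eq:AB}
\cA\cB=\cos\delta-z\cos\alpha+z(1-p)e^{i\alpha}\sin^2\delta+\frac{K(u)(e^{i\delta}-1)+K(v)(e^{-i\delta}-1)}2 .
\end{equation}

So everything is determined by $K$, and we shall compute its inverse. Consider the sequences of $h$-atoms whose partial sums of $h$ first reach $-1$ at the last term. Let $U(Y)$ be their total weight, with an extra factor $2/(1+\tau Y)$ per atom. Since $K(1)<0$, the function $U$ is holomorphic near $\{\re Y\ge0\}\cup\{\infty\}$, and $|U|<1$ on this set. Decomposing at the first atom shows that $U(Y)\neq0$ for finite $Y$, and that
\begin{equation}\label{eq:inverse}
K(U(Y))=\tau Y .
\end{equation}
Put $\Phi=zU$, and let $\Phi_e,\Phi_o$ be its even and odd parts. By \eqref{eq:K} and \eqref{eq:inverse},
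\begin{equation}\label{eq:PhiR}
\Phi(Y)=\frac{z^2}{2\tau Y}-\frac{z^2(1-pz^2R/4)}{2\tau^2Y^2}+O(Y^{-3}),\qquad Y\to\infty.
\end{equation}

\begin{lemma}
For imaginary $Y$,
\begin{equation}\label{eq:quad}
(1+\tau Y)\Phi(Y)+(1-\tau Y)\Phi(-Y)=z^2+\Phi_e^2-\tau^2\Phi_o^2 .
\end{equation}
Equivalently, $(1-\Phi_e)^2-(Y+\tau\Phi_o)^2=1-z^2-Y^2$.
\end{lemma}

\begin{proof}
Take $u=U(Y)$ and $v=U(-Y)$ in \eqref{eq:kernel}. Then $\cA=0$, so $4uv=z(uQ(u,0)+vQ(v,0))$. By \eqref{eq:K}, this reads
\[
(1+\tau Y)u+(1-\tau Y)v=z+pzuv+\tfrac12z(1-p)(u^2+v^2).
\]
Multiply by $z$ and use $\tau^2=2p-1$.
\end{proof}

\section{Exact solution}\label{sec:exact}

Let $0<L<\pi/\beta$ and $\omega=\beta L$. We use the Jacobi theta functions with nome $\nq=e^{-2L}$ \cite[Chapter 21]{WW},
\[
\theta_1(x)=2\sum_{k\ge0}(-1)^k\nq^{(k+1/2)^2}\sin(2k+1)x,\qquad \theta_4(x)=1+2\sum_{k\ge1}(-1)^k\nq^{k^2}\cos2kx .
\]
Put $Z=\theta_4'/\theta_4$ and $g=\beta+Z(\omega)$, and define
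\[
Y(x)=\frac{\theta_1'(0)}{g\,\theta_4(0)}\frac{\theta_1(x)}{\theta_4(x)},\qquad
\varphi(x)=\frac{\theta_1'(0)}{g\,\theta_4(\omega)}\frac{e^{\beta x}\theta_1(x+\omega)}{\theta_4(x)},\qquad
\eta=Y(\omega)=\varphi(0).
\]

\begin{theorem}\label{thm:exact}
We have $0<\eta<1$, with $\eta\to1$ as $L\to0$ and $\eta\to0$ as $L\to\pi/\beta$. If $z=\sqrt{1-\eta^2}$, then $\Phi$ extends holomorphically to the complement of a negative real segment, and
\begin{equation}\label{eq:exact}
\tau\big(1-\Phi(Y(x))\big)=Y(x)-\frac{(1-\tau)\varphi(x)-(1+\tau)\varphi(-x)}2,\qquad -\frac\pi2<\re x<\frac{3\pi}2 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the range of $\eta$.} Put $\varrho=e^{-\pi^2/L}$, $t=\pi x/(2L)$, and
\[
\Sh t=\sum_{k\ge0}(-1)^k\varrho^{k(k+1)/2}\sinh(2k+1)t,\qquad \Ch t=\sum_{k\ge0}\varrho^{k(k+1)/2}\cosh(2k+1)t .
\]
By Poisson summation, $\theta_1(x)$ and $\theta_4(x)$ equal $e^{-x^2/2L}\Sh t$ and $e^{-x^2/2L}\Ch t$, up to a common positive constant. Hence
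\begin{equation}\label{eq:modular}
g=\frac\pi{2L}\frac{\Ch'(\lambda/2)}{\Ch(\lambda/2)}>0,\qquad
\varphi=\frac{\Sh'(0)\Sh(t+\lambda/2)}{\Ch'(\lambda/2)\Ch t},\qquad
\eta=\frac{\Sh'(0)}{\Ch(0)}\,\frac{\Sh(\lambda/2)}{\Ch'(\lambda/2)}.
\end{equation}
The first factor of $\eta$ is $\prod_{k\ge1}\big(\frac{1-\varrho^k}{1+\varrho^k}\big)^2<1$, by the triple product formula. The second is less than $1$ by termwise comparison, and positive because $\theta_1(\omega)>0$. The two limits follow from $\varrho\to0$ and from $\theta_1(\pi)=0$.

\emph{Step 2: the formula solves \eqref{eq:quad}.} The quasi-periodicity of the theta functions shows that $Y$ and $\varphi$ have period $2iL$. For $\varphi$ this uses $\omega=\beta L$. Moreover,
\begin{equation}\label{eq:ident}
Y(x+\pi)=Y(-x)=-Y(x),\qquad \varphi(x+\pi)=-e^\lambda\varphi(x),\qquad \varphi(x)\varphi(-x)=\eta^2-Y(x)^2 .
\end{equation}
The last identity is the addition formula
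\[
\theta_1(\omega+x)\theta_1(\omega-x)\theta_4(0)^2=\theta_1(\omega)^2\theta_4(x)^2-\theta_4(\omega)^2\theta_1(x)^2 .
\]
Near the pole, at $x=iL+\epsilon$, we have
\begin{equation}\label{eq:pole}
Y=\frac{\theta_1'(0)\theta_4(\epsilon)}{g\,\theta_4(0)\theta_1(\epsilon)},\qquad
\frac\varphi Y=e^{\beta\epsilon}\frac{\theta_4(0)\theta_4(\omega+\epsilon)}{\theta_4(\omega)\theta_4(\epsilon)}=1+g\epsilon+O(\epsilon^2).
\end{equation}
Thus $\varphi=Y+1+O(1/Y)$ there.

The function $Y$ is a positive multiple of the Jacobi sine. It maps the strip in \eqref{eq:exact}, taken modulo $2iL$, two-to-one onto the sphere minus a negative segment, identifying $x$ with $\pi-x$. It maps the imaginary axis onto itself.

Since $e^\lambda=(1+\tau)/(1-\tau)$, the right side of \eqref{eq:exact} is invariant under $x\mapsto\pi-x$, by \eqref{eq:ident}. Its poles cancel, by \eqref{eq:pole}. So \eqref{eq:exact} defines a holomorphic function $\tilde\Phi$ of $Y$ off the segment, with $\tilde\Phi(\infty)=0$. The even and odd parts of $\varphi$ are $1-\tilde\Phi_e$ and $Y+\tau\tilde\Phi_o$. The last identity in \eqref{eq:ident} therefore says that $\tilde\Phi$ solves \eqref{eq:quad}.

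\emph{Step 3: uniqueness.} First let $L$ be small. At $\varrho=0$ we have $Y=\tau^{-1}\tanh t$ and $\varphi=Y+1$. As $\varrho\to0$, the function $\varphi-Y-1$ tends to zero uniformly on the lines $\re t=\pm1$. It is periodic and holomorphic between them, so it also tends to zero there. Hence $|\tilde\Phi|\le\frac14$ on the imaginary axis for small $L$. The same holds for $\Phi$, since $|\Phi|\le z$.

Letting $Y\to\infty$ in \eqref{eq:quad} shows that $(1+\tau Y)\Phi$ and $(1+\tau Y)\tilde\Phi$ both tend to $z^2/2$. Their difference $F$ thus lies in the Hardy space $H^2$ of the right half-plane. In particular $F(Y)$ and $F(-Y)$ are orthogonal in $L^2(i\mathbb R)$. Subtracting the two copies of \eqref{eq:quad},
\[
\sqrt2\,\|F\|_2\le\tfrac12\|\Phi_e-\tilde\Phi_e\|_2+\tfrac12\|\Phi_o-\tilde\Phi_o\|_2\le\|\Phi-\tilde\Phi\|_2\le\|F\|_2 .
\]
So $\Phi=\tilde\Phi$ for small $L$.

Finally, the Taylor coefficients of $\Phi$ and $\tilde\Phi$ at infinity are real analytic in $L\in(0,\pi/\beta)$. For $\Phi$, each is a polynomial in $z$ and the coefficients of $K$, and these are power series in $z$ converging for $z<1$. The equality therefore holds for all $L$.
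\end{proof}

\section{Expansions near $q=4$}\label{sec:asym}

From now on $\beta\to0$, so $\tau\sim\pi\beta/2$. We let $L\to\infty$ with $L\le\pi/\beta$, and $o(1)$ refers to this joint limit. Put
\[
\kappa=\frac\pi\beta-L,\qquad \varsigma=\frac{\sin\omega}\beta\asymp\min(L,\kappa),\qquad m=1-\cos\omega\asymp\beta^2L^2,\qquad a=\frac{4e^{-L}}\beta .
\]
The formulas of Theorem~\ref{thm:exact} are holomorphic in $L$. The expansions below use only the first terms of the theta series. They remain valid for complex $L$ within distance $1$ of the real values, where we take the formulas as definitions. The first ones are
\begin{equation}\label{eq:eta}
g=\beta(1+O(\nq L)),\qquad \eta=a\beta\varsigma(1+O(\nq L)),\qquad a\beta\sqrt\xi=e^\kappa .
\end{equation}

Let $z=e^{-\mu/N}$ with $\mu>0$ fixed. By \eqref{eq:eta} and the intermediate value theorem, we can choose $L\to\infty$ with $\eta^2=1-z^2$. Then $L=O(\log N)$ and $e^\kappa\varsigma\sim\sqrt{2\mu\xi/N}$. In the three cases of Theorem~\ref{thm:walk}, this gives
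\begin{equation}\label{eq:cases}
\text{(a) }\ \varsigma\to\infty;\qquad
\text{(b) }\ \varsigma\sim\kappa\to W(\sqrt{2\mu});\qquad
\text{(c) }\ \varsigma\sim\kappa\sim\sqrt{2\mu\xi/N}.
\end{equation}
In cases (b) and (c), also $\cos\omega\to-1$.

In case (a) we have $\kappa=\frac12\log(\xi/N)-\log\varsigma+O(1)$. The derivative of $\log\tan(\beta\kappa/2)$ in $\kappa$ is $1/\varsigma$, and $\varsigma$ is $1$-Lipschitz in $\kappa$. Therefore
\begin{equation}\label{eq:dN}
d_N/\sqrt N\sim\tau\tan(\beta\kappa/2)=\tau\beta\varsigma/m\qquad\text{in case (a).}
\end{equation}

\subsection{The susceptibility}

\begin{lemma}\label{lem:susc}
We have $R\to8-\frac23\pi^2$ and
\begin{equation}\label{eq:susc}
(zR)'=2\pi^2-8+o(1)-4\pi^2\,\frac{\cos\omega+o(1)}\varsigma .
\end{equation}
Moreover, $\xi(zR-R(1))$ converges uniformly on $\{\kappa\in\mathbb C:|\kappa|\le1\}$ to a function whose derivative at $0$ is $-4\pi^2$.
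\end{lemma}

\begin{proof}
Let $\Lambda/\beta^2$ be the coefficient of $Y^{-2}$ in $\varphi$ at the pole. By \eqref{eq:PhiR},
\begin{equation}\label{eq:RLambda}
R=\frac4p\Big(\frac1{z^2}-\frac{2\tau^2\Lambda}{\beta^2z^4}\Big).
\end{equation}
Expand \eqref{eq:pole} to third order, and then use $Z(x)=4\nq\sin2x+O(\nq^2|\sin2x|)$. This gives
\begin{align*}
\Lambda&=\frac{\beta^2}6+\frac{\beta^2}{g^2}\Big(\frac{Z'(\omega)}2+\frac{Z''(\omega)}{6g}-\frac{\theta_1'''(0)}{6\theta_1'(0)}\Big)\\
&=\frac{1+\beta^2}6+4\nq(\cos2\omega-2\varsigma\cos\omega)+O(\nq^2L^2).
\end{align*}
In particular $\Lambda\to\frac16$, which gives the limit of $R$.

By Cauchy's estimate we may differentiate the expansions of $\Lambda$ and $\eta$ in $L$. For real $L$ we have $\varsigma-\cos\omega\gtrsim1+\varsigma$, and we obtain
\[
\frac{d\Lambda}{dL}=16\nq(\varsigma-\cos\omega)(\cos\omega+\beta^2\varsigma)+O(\nq^2L^2),\qquad
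\frac{d(z^2)}{dL}=32\nq\varsigma(\varsigma-\cos\omega)(1+o(1)).
\]
Thus $d\Lambda/d(z^2)=(\cos\omega+o(1))/(2\varsigma)$. Differentiating \eqref{eq:RLambda} yields \eqref{eq:susc}.

For $|\kappa|\le1$ we have $\xi(1-z^2)\to\kappa^2e^{2\kappa}$ and $\xi(\Lambda-\Lambda|_{\kappa=0})\to\frac14(e^{2\kappa}(1+2\kappa)-1)$. Together with \eqref{eq:RLambda}, this proves the last claim.
\end{proof}

\begin{remark}
The function $(zR)'$ is the string susceptibility. At $z=e^{-\mu/\xi}$ it converges to $2\pi^2-8+4\pi^2/W(\sqrt{2\mu})$. This crossover function joins a logarithmic singularity ($\gamma_{\mathrm{str}}=0$) at large $\mu$ to the divergence $\mu^{-1/2}$ ($\gamma_{\mathrm{str}}=\frac12$) at small $\mu$, as predicted in \cite{Dav97}.
\end{remark}

\subsection{The exponents of the two walks}

For $\re y>-1$ and $\chi=\arccos y$, put
\[
\cE(y)=\varsigma\,\chi\sin\chi-\tfrac12\cos\omega\,\big(\chi^2-\tfrac{\pi^2}4\big)y .
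\]
This expression is even in $\chi$, so it is holomorphic in $y$.

\begin{lemma}\label{lem:K}
Let $y_u=\tau(1-zu)/(am)$. Uniformly for $y_u$ in compact subsets of $\{\re y>-1\}$, the function $K$ extends holomorphically, and
\begin{equation}\label{eq:Kexp}
mK(u)=\tau^2(1-zu)-\tau a\beta^2\big(\cE(y_u)+o(1+|\varsigma|)\big).
\end{equation}
For real $z\le1$, the series \eqref{eq:K} converges at the real points $u$ of this range.
\end{lemma}

\begin{proof}
For bounded $x$ we have $Y/a=\sin x+O(\nq L)$ and $\varphi/a=e^{\beta x}\sin(x+\omega)+O(\nq L)$. Insert this in \eqref{eq:exact}, with $x=\frac\pi2-\chi$ and $1\pm\tau=e^{\pm\lambda/2}/\cosh\frac\lambda2$. We get
\[
\frac{\tau(1-\Phi)-mY}a=\cos\omega\cos\chi-\frac{\cosh\beta\chi\,\cos\chi\,\cos\omega-\sinh\beta\chi\,\sin\chi\,\sin\omega}{\cosh(\lambda/2)}+O(\nq L).
\]
We need the error to be $o(\beta^2)$ even when $\beta$ is very small. For fixed $L$ and $x$, the error is holomorphic in $\beta$ and is $O(\nq L)$ on the disc $|\beta|\le1/L$. It vanishes at $\beta=0$. It is also even, because $\beta\mapsto-\beta$ preserves $Y/a$, reverses $\tau$, and sends $\varphi(x)/a$ to $-\varphi(-x)/a$. By the Schwarz lemma the error is $O(\beta^2\nq L^3)$ on this disc. The same bound is trivial for $\beta\ge1/L$.

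Expanding the hyperbolic functions, with $y=Y/a$,
\begin{equation}\label{eq:Phiexp}
\frac{\tau(1-\Phi)}{am}=y+\frac{\beta^2}m\big(\cE(y)+o(1)\big)=y+O(1/L).
\end{equation}
By Rouch\'e's theorem, the equation $\Phi(ay)=zu$ has a holomorphic solution $y=y_u+O(1/L)$ on any given compact convex subset of the half-plane. By \eqref{eq:inverse}, $K(u)=\tau ay$ when $y_u\ge1$ is real. This identity extends by analytic continuation, and \eqref{eq:Phiexp} gives \eqref{eq:Kexp}. The last claim is Pringsheim's theorem, as $Q$ has nonnegative coefficients. The case $z=1$ follows by monotone convergence.
\end{proof}

Put $\Psi_a=\sqrt{2\mu+\delta^2}$, $\Psi_b=\Psi$ and $\Psi_c=\sqrt{2\mu}+\delta^2/2$. Let $\Psi_*$ denote whichever of these corresponds to the case at hand.

\begin{proposition}\label{prop:AB}
Let $z=e^{-\mu/N}$, $\alpha=\ha/\sqrt N$, $\delta=\hd/d_N$ and $r_N=2\tau^2\sqrt N/m$. Then
\[
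\frac{2N}{r_N}\,\cA\to\Psi_*(\mu,\hd)+i\ha,\qquad r_N\,\cB\to\Psi_*(\mu,\hd)-i\ha .
\]
The convergence is locally uniform in $\mu>0$. It holds for real $(\ha,\hd)$, and for complex $(\ha,\hd)$ near $0$. In cases (b) and (c), the first limit also holds at $\mu=0$. Finally, $r_N\to\infty$, $N/r_N\to\infty$, and $r_N/d_N$ tends to $0$, $\pi$, $\infty$ in cases (a), (b), (c) respectively.
\end{proposition}

\begin{proof}
The last sentence follows from $r_N\asymp\sqrt N/L^2$, \eqref{eq:cases} and \eqref{eq:dN}.

\emph{Cases (a) and (b).} Define $s$ by $\sinh s=\tau\delta/(am)$. By \eqref{eq:eta} and \eqref{eq:dN}, $\sinh s$ tends to $\hd/\sqrt{2\mu}$ in case (a), and to $\hd e^{-\kappa}$ in case (b). The numbers $\alpha,\delta,\eta$ are all $O(L^2e^{-L})$, and $K(u),K(v)=O(e^{-L})$. We have $y_u=-i\sinh s+O(1/L)$ and $y_v=i\sinh s+O(1/L)$. Taking $\chi=\frac\pi2\mp is$,
\[
\cE(\pm i\sinh s)=\tfrac\pi2\big(\varsigma\cosh s-\cos\omega\,s\sinh s\big)\mp iJ,\qquad J=\varsigma s\cosh s-\tfrac12\cos\omega\,s^2\sinh s .
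\]
Adding the two instances of \eqref{eq:Kexp} gives
\begin{equation}\label{eq:Aexp}
\frac m{\tau^2}\cA=i\alpha+a\beta\big(\varsigma\cosh s-\cos\omega\,s\sinh s+o(1+|\varsigma|)\big).
\end{equation}
Subtracting them gives
\[
i\delta\big(K(u)-K(v)\big)=2a^2m\sinh^2s+2a^2\beta^2\big(J\sinh s+o(1+|\varsigma|)\big).
\]
Since $1-p=(1-\tau^2)/2$, the Taylor expansion of \eqref{eq:AB} is
\[
2\cA\cB=\eta^2+\alpha^2-\tau^2\delta^2+i\delta\big(K(u)-K(v)\big)+O(L^6e^{-3L}).
\]
Here $\tau^2\delta^2=a^2m^2\sinh^2s$ and $2m-m^2=\beta^2\varsigma^2$. Hence
\begin{equation}\label{eq:ABexp}
2\cA\cB=\alpha^2+a^2\beta^2\big(\varsigma^2\cosh^2s+2\varsigma s\sinh s\cosh s-\cos\omega\,s^2\sinh^2s+o(1+|\varsigma|^2)\big).
\end{equation}
In case (a), only the highest powers of $\varsigma$ survive in \eqref{eq:Aexp} and \eqref{eq:ABexp}, and $a\beta\varsigma\sqrt N\to\sqrt{2\mu}$. In case (b), $\cos\omega\to-1$ and $e^\kappa(\kappa\cosh s+s\sinh s)\to\Psi(\mu,\hd)$. In both cases,
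\begin{equation}\label{eq:limits}
\sqrt N\,\frac m{\tau^2}\cA\to\Psi_*+i\ha,\qquad 2N\cA\cB\to\Psi_*^2+\ha^2 .
\end{equation}
Dividing gives the limit of $r_N\cB$.

\emph{Case (c).} Use for a moment the scalings of case (b), and regard the left sides of \eqref{eq:limits} as functions of $(\kappa,\ha,\hd^2)$. They are holomorphic on a fixed polydisc around $0$. The computation above shows that they converge uniformly there, with $\Psi=\kappa+\hd^2+{}$(terms of degree at least $2$).

We claim that $\cA$ has no constant term, and that $\cA\cB$ has no terms of degree at most $1$. At $\kappa=0$ we have $z=1$ and $\varphi=-e^{\beta x}Y$. Hence $\Phi=1-2Y/\tau+O(Y^2)$, that is,
\begin{equation}\label{eq:K1}
K(u)=\tfrac12\tau^2(1-u)+O((1-u)^2).
\end{equation}
This proves the claim for $\cA$. By \eqref{eq:AB}, it also shows that the coefficient of $\delta^2$ in $\cA\cB$ vanishes. At $\delta=0$ we have $\cA\cB=1-z\cos\alpha$, which is of second order in $(\kappa,\ha)$. The claim follows.

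The scalings of case (c) amount to evaluating these functions at
\[
\sqrt{\xi/N}\,\big(\sqrt{2\mu}+o(1),\ \ha,\ \hd^2/2\big).
\]
By Cauchy's estimates, only the terms of lowest degree survive, and their coefficients converge. This gives \eqref{eq:limits} with $\Psi_c$.
\end{proof}

\section{The walk converges in all three regimes}\label{sec:walk}

\subsection{The limit in the critical window}

Let $\cL^\mu$ be the symmetric L\'evy process with
\[
\E e^{i\delta\cL^\mu(l)}=\exp\big(-l(\Psi(\mu,\delta)-\sqrt{2\mu})\big).
\]
For instance, $\cL^0$ has exponent $\delta\arcsinh\delta$. We describe the limit through its values at exponential times. The function $\Gamma$ below is the scaling limit of the burger stack.

\begin{definition}\label{def:limit}
Given $\mu_1,\mu_2,\ldots>0$, define a Markov chain $(S,D,\Gamma)$, where $\Gamma$ is a function on $(-\infty,S]$. Initially $S=D=0$ and $\Gamma(-l)=\cL^0(l)$. At step $k$, take independent copies $\cL,\cL'$ of $\cL^{\mu_k}$, and independent exponential variables $\zeta,\zeta'$ of rate $\sqrt{2\mu_k}$.
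\begin{itemize}
\item \textbf{Descent.} For $0\le l\le\zeta$, solve
\begin{equation}\label{eq:descent}
\mathcal Z(l)=D+\cL(l)-\pi\int_0^l\sgn\big(\mathcal Z(l')-\Gamma(S-l')\big)\,dl',
\end{equation}
where $\sgn0$ may be any number in $[-1,1]$.
\item \textbf{Ascent.} Keep $\Gamma$ below level $S-\zeta$, and set $\Gamma(S-\zeta+l)=\mathcal Z(\zeta)+\cL'(l)$ for $0\le l\le\zeta'$. The new values of $S$ and $D$ are $S-\zeta+\zeta'$ and $\mathcal Z(\zeta)+\cL'(\zeta')$.
\end{itemize}
The process $(\mathsf S,\mathsf D)$ is the continuous process with stationary increments that has the following property for every choice of $(\mu_k)$. Its values at the partial sums of independent exponential times of rates $\mu_k$ have the law of the first two coordinates of this chain.
\end{definition}

Equation \eqref{eq:descent} has at most one solution. Indeed, the difference of two solutions is Lipschitz, and its square has nonpositive derivative. The law of $(\mathsf S,\mathsf D)$ is also unique. The characteristic function of consecutive increments is continuous in their durations, and the definition fixes its Laplace transform. The existence of all these objects will come out of the proof.

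In case (c), $\mathsf Z$ is centered Gaussian given $\mathsf S$, with $\mathsf Z_0=0$ and conditional variance $\mathsf S_s+\mathsf S_t-2\min_{[s,t]}\mathsf S$ for $\mathsf Z_t-\mathsf Z_s$. It is the head of a Brownian snake \cite{LG99}. Over an exponential time of rate $\mu$, the fall of $\mathsf S$ to its minimum and the subsequent rise are independent exponentials of rate $\sqrt{2\mu}$. So $(\mathsf S,\mathsf Z)$ is described by the same chain, with $\Psi_c$ in place of $\Psi$ and with the descent $\mathcal Z(l)=\Gamma(S-l)$.

\subsection{Geometric times and the stack}

Let $z=e^{-\mu/N}$, and let $\sG$ be independent of $X$ with $\P(\sG=n)=(1-z)z^n$. Then $X(0,\sG-1)$ equals $w$ with probability $(1-z)\wt(w)$. By Section~\ref{sec:gf}, its segments are the steps of a killed random walk. The atoms of its final closed word, read from the right, are the steps of an independent killed random walk. The step generating functions are $1-\cB$ and $1-\cA$.

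Speed up these walks by $r_N$ and $2N/r_N$, and record the sums of $(h+c+f)/\sqrt N$ and $(c-h)/d_N$. By Proposition~\ref{prop:AB} and Skorokhod's theorem on random walks \cite[Theorem 16.14]{Kal02}, they converge in the Skorokhod topology to
\begin{equation}\label{eq:walks}
(l,\cL(l))_{l\le\zeta}\qquad\text{and}\qquad(-l,\cL'(l))_{l\le\zeta'},
\end{equation}
defined with the exponent $\Psi_*$. At $z=1$ the atoms have total weight $1$, by \eqref{eq:K1}. So the past $X(-\infty,-1)$ is an i.i.d.\ sequence of atoms. In cases (b) and (c), its walk converges to $(-l,\cL^0(l))_{l\ge0}$.

The \textbf{discrepancy} of a set of burgers is its number of hamburgers minus its number of cheeseburgers. At time $n$, place the top of the stack at level $S_n$. For $l\le S_n$, let $\Gamma_n(l)$ be $D_n$ minus the discrepancy of the burgers above level $l$. An order does not change $\Gamma$ below the burger it removes.

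\begin{lemma}\label{lem:stack}
\begin{itemize}
\item[(i)] Read a closed word, or the past, from the right in atoms, with partial sums $(h_j,c_j)$. The last $j$ atoms supply the top $-\min_{[0,j]}h-\min_{[0,j]}c$ burgers of the stack. The discrepancy of these burgers lies between the values of $c-h$ at the times when $h$ and $c$ attain these minima.
\item[(ii)] Read segments from time $0$, and let $(S^k,D^k)$ be the value of $(S,D)$ just before the $k$-th unmatched $\lF$. This order removes a hamburger if $D^k>\Gamma_0(S^k)$, and a cheeseburger if $D^k<\Gamma_0(S^k)$.
\item[(iii)] Let $O_k$ be the sum of $c-h$ over the first $k$ segments. For $1\le i<j$,
\begin{equation}\label{eq:restore}
D^j\le\max\Big\{D^i-(j-i),\ 1+\max_{i\le k<j}\Gamma_0(S^k)\Big\}+\operatorname*{osc}_{[i,j]}O,
\end{equation}
and the symmetric lower bound holds.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A hamburger survives exactly when $h$ reaches a new minimum, and similarly for cheeseburgers. If the minima are attained at times $i$ and $i'$, the discrepancy is $c_{i'}-h_i$. This lies between $c_{i'}-h_{i'}$ and $c_i-h_i$.

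(ii) Just before this order, no burger made after time $0$ remains. The old stack has lost its top $i$ hamburgers and its top $j$ cheeseburgers, where $S^k=-i-j$ and $D^k=j-i$. The inequality $D^k>\Gamma_0(S^k)$ says that the top $i+j$ old burgers include more than $i$ hamburgers and fewer than $j$ cheeseburgers. The topmost remaining burger is then a hamburger. The other case is symmetric.

(iii) Consider the last $k\in[i,j)$ with $D^k\le\Gamma_0(S^k)$. By (ii), each later unmatched $\lF$ before the $j$-th lowers $D$ by one. If there is no such $k$, all $j-i$ of them do.
\end{proof}

\subsection{Tightness}

Put $\Delta(n)=\tau\sqrt n\tan(\frac\beta4\log\frac{2\xi}n)$ for $1\le n\le\xi$, and $\Delta(n)=\Delta(\xi)(n/\xi)^{1/4}$ for $n\ge\xi$. Then $\Delta(1)\asymp1$, and $\Delta(N)\asymp d_N$ in all three cases. For $n\le\xi$,
\[
\frac{d\log\Delta}{d\log n}=\frac12-\frac\beta{2\sin(\frac\beta2\log\frac{2\xi}n)} .
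\]
This is bounded, and it is at least $\frac14$ unless $n$ or $\xi/n$ is at most $e^{2\pi}$. Hence
\begin{equation}\label{eq:Delta}
\Delta(n)\lesssim(n/N)^{1/4}\Delta(N),\qquad 1\le n\le N .
\end{equation}

\begin{lemma}\label{lem:moment}
We have $\E D_n^8\lesssim\Delta(n)^8$, uniformly in $n\ge1$ and in $q$ close to $4$.
\end{lemma}

\begin{proof}
Suppose that the bound fails along a sequence with $q\downarrow4$. Since $|D_n|\le n$, we have $n\to\infty$. We may assume that $n/\xi$ converges in $[0,\infty]$. Take $z=e^{-1/n}$. If the limit is $0$ or $\infty$, use case (a) or (c) with $N=n$. Otherwise use case (b) with $\mu=\xi/n$. In all cases $d_N\asymp\Delta(n)$.

The event $\{\sG\ge n\}$ has probability $1/e$, and given this event $\sG-n$ is distributed as $\sG$. By stationarity of the increments, $\|D_n\|_8\lesssim\|D_\sG\|_8$. So it suffices to show that $D_\sG/d_N$ has uniformly exponential tails.

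Take $\ha=0$ and $\hd=\pm i\theta$, with $\theta>0$ small and fixed. By Proposition~\ref{prop:AB}, $\cA$ and $\cB$ are positive and comparable to their values at $\theta=0$. The series for $K$ converge by Lemma~\ref{lem:K}. Since $\cA>0$, so do the series for closed words and for $Q$.

It follows that $c-h$ of the final closed word has exponential tails at scale $d_N$. It also follows that $e^{\pm\theta O_k/d_N}$, set to zero after killing, is a supermartingale. So $\max|O|$ has such tails too. The number of segments is geometric with mean $O(r_N)$. In cases (a) and (b) this is $O(d_N)$, and the proof is complete.

In case (c), \eqref{eq:restore} and $D^1=O_1$ give
\[
\max_k|D^k|\le1+3\max|O|+\max_{[-k_0,0]}|\Gamma_0|,\qquad k_0=-\min_{[0,\sG]}S .
\]
Take $\mu=0$, $\ha=-i\theta$ and $\hd=\pm i\theta$ in Proposition~\ref{prop:AB}. The first limit is $\theta-\theta^2/2>0$. Hence, for the atoms of the past,
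\[
\exp\big(\theta(h_j+c_j)/\sqrt N\pm\theta(h_j-c_j)/d_N\big)
\]
is a supermartingale. Up to the time when $k_0$ burgers have been found, $h_j+c_j\ge-k_0$. The variable $k_0$ is independent of the past. By Lemma~\ref{lem:stack}(i),
\[
\P\Big(\max_{[-k_0,0]}|\Gamma_0|>t\,d_N\Big)\le2e^{-\theta t}\,\E e^{\theta k_0/\sqrt N}.
\]
The expectation is bounded for small $\theta$, because $S$ is a simple random walk.
\end{proof}

By Lemma~\ref{lem:moment} and \eqref{eq:Delta}, $\E(D_n/d_N)^8\lesssim(n/N)^2$ for $1\le n\le N$. Kolmogorov's criterion gives the tightness in Theorem~\ref{thm:walk}.

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
By tightness and the uniqueness argument after Definition~\ref{def:limit}, it suffices to find the joint limit of the increments over consecutive independent geometric times.

In case (a), the number of unmatched $\lF$'s in each time interval is $O(r_N)=o(d_N)$ in probability. The increments are therefore asymptotically independent. By \eqref{eq:all}, their characteristic functions have the same limit as $(1-z)/(\cA\cB)$, namely $2\mu/(2\mu+\ha^2+\hd^2)$. This is the law of planar Brownian motion at an exponential time of rate $\mu$.

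Now consider cases (b) and (c). By Skorokhod representation, assume that the walk of the past and the walks \eqref{eq:walks} of each time interval converge almost surely. We divide levels by $\sqrt N$ and discrepancies by $d_N$. Note that $d_N=o(\sqrt N)$.

Say that functions $g_N$ converge \textbf{regularly} to $g$ if they are locally uniformly bounded and $g_N(l_N)\to g(l)$ whenever $l_N\to l$, for all $l$ outside a countable set. This follows from Skorokhod convergence. For us the exceptional set will consist of the jump times of the limit and finitely many junction levels. We show by induction on the steps that $(S,D,\Gamma)$ converges to the chain, with $\Gamma$ converging regularly.

\emph{The initial stack.} For the atoms of the past, both $h/\sqrt N$ and $c/\sqrt N$ converge to $-l/2$. So their running minima are attained within rescaled time $o(1)$ of the current time. By Lemma~\ref{lem:stack}(i), the rescaled $\Gamma_0(-\,\cdot\,)$ converges regularly to a copy of $\cL^0$.

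\emph{Descent in case (b).} The $k$-th unmatched $\lF$ occurs at rescaled depth $k/r_N+o(1)$, uniformly in $k$. Let $\Theta_N(l)$ be the discrepancy of the burgers removed by the first $\lfloor r_Nl\rfloor$ of these orders, divided by $d_N$. Since $r_N/d_N\to\pi$, every subsequence has a further subsequence along which $\Theta_N$ converges uniformly to a $\pi$-Lipschitz function $\Theta$. The rescaled $D^{\lfloor r_Nl\rfloor}$ then converges regularly to $\mathcal Z=D+\cL-\Theta$.

Suppose that $l$ is not exceptional and $\mathcal Z(l)>\Gamma(S-l)$. For large $N$, the corresponding discrete inequality holds throughout a fixed neighbourhood of $l$. By Lemma~\ref{lem:stack}(ii), $\Theta'=\pi$ in this neighbourhood. Likewise $\Theta'=-\pi$ if the opposite inequality holds. Thus $\mathcal Z$ solves \eqref{eq:descent}, and by uniqueness the whole sequence converges. The endpoint $\zeta$ is independent of $\cL$, so it is almost surely a continuity point. Hence the rescaled value of $D$ after the last segment tends to $\mathcal Z(\zeta)$.

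\emph{Descent in case (c).} First, \eqref{eq:restore} shows that the rescaled $D^k$ stay bounded. Now apply \eqref{eq:restore} and its symmetric version to the last $\epsilon r_N$ segments. The term $j-i$ is much larger than $d_N$, so only the term with $\Gamma$ matters. Almost surely $\zeta$ is not exceptional for $\cL$ or for $\Gamma(S-\cdot)$. Letting $N\to\infty$ and then $\epsilon\to0$, the rescaled value of $D$ after the last segment tends to $\Gamma(S-\zeta)$.

\emph{Ascent.} The final closed word changes the rescaled $S$ and $D$ by $\zeta'+o(1)$ and $\cL'(\zeta')+o(1)$. As for the initial stack, its surviving burgers form a layer whose profile, read from the top, converges regularly to $\cL'$. Time reversal preserves the law of a L\'evy process, so this is the layer in Definition~\ref{def:limit}. The closed word has only $o(\sqrt N)$ unmatched orders.

It remains to see what is left of the old stack. It has lost its top $\zeta\sqrt N/2+o(\sqrt N)$ burgers of each type, because $D$ moved by $O(d_N)$ during the descent. The old $\Gamma$ is also locally $O(d_N)$. So all these burgers lay within depth $\zeta\sqrt N+o(\sqrt N)$, and $\Gamma$ is unchanged below that depth. Between the deepest removed burger and the new layer there remains a run of $o(\sqrt N)$ burgers of a single type. On this run $\Gamma$ is monotone, so it stays $O(d_N)$. Hence the new $\Gamma$ converges regularly, which completes the induction.
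\end{proof}

\section{Pinch points}\label{sec:pinch}

Lemma~\ref{lem:susc} shows that, for $q$ close to $4$, the function $R$ stays bounded and $(zR)'\to\infty$ as $z\uparrow1$. By \eqref{eq:renewal}, all the intervals $I_k$ then exist almost surely.

\begin{proof}[Proof of Theorem~\ref{thm:pinch}]
Write $R_*=8-\frac23\pi^2$ and $\chi_*=2\pi^2-8$, and let $\mathcal U(z)$ be the sum in \eqref{eq:renewal}.

(a) The expected number of $k$ with $\epsilon N\le|I_k|\le N/\epsilon$ is at most a constant, depending on $\epsilon$, times $\mathcal U(e^{-1/N})-\mathcal U(e^{-2/N})$. By \eqref{eq:cases} and \eqref{eq:susc}, both terms tend to $\chi_*/R_*^2$. So this number tends to zero.

(b) With $\kappa=W(\sqrt{2\mu})$, the same formulas give
\[
\E e^{-\mu|I_1|/\xi}\to1-\frac{R_*^2}{\chi_*+4\pi^2/\kappa}=\Big(1-\frac{R_*^2}{\chi_*}\Big)+\frac{R_*^2}{\chi_*}\cdot\frac1{1+\chi_*\kappa/(4\pi^2)} .
\]
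The last fraction tends to $1$ as $\mu\to0$, and to $0$ as $\mu\to\infty$. So the steps of the random walk $|I_k|/\xi$ converge in law to a mixture of an atom at $0$ and the stated law on $(0,\infty)$. Steps equal to zero do not affect the range.

(c) Now $1-\E e^{-\mu|I_1|/N}\sim\frac{R_*^2}{4\pi^2}\sqrt{2\mu\xi/N}$. Hence $|I_k|/N$, with $k$ sped up by $\sqrt{N/\xi}$, converges to a $\frac12$-stable subordinator. This subordinator is strictly increasing, so the ranges converge too.

We turn to the blocks. Let $\Sigma(j)$ be the length of the excursion of $S$ above level $-j$ that straddles time $0$. Along a primitive word, $S$ stays strictly above its initial value until the end. Thus $|I_k|=\Sigma(j_k)$ for some depth $j_k$, and $\mathcal P$ is contained in the range of $\Sigma$.

The process $\Sigma(\lfloor l\sqrt N\rfloor)/N$ also converges to a $\frac12$-stable subordinator $\hat\Sigma$. In any joint subsequential limit, the limit of $\mathcal P/N$ is a subset of the closed range of $\hat\Sigma$, and has the same law. Each open interval with rational endpoints is hit by the two sets with equal probability, so the sets are equal almost surely. Since $\hat\Sigma$ is strictly increasing, the depths $j_k/\sqrt N$ become dense in $[0,\infty)$.

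By Theorem~\ref{thm:walk}, $H=S/2+o(\sqrt N)$. So the pinch points $p_k$ become dense, at scale $\sqrt N$, along the ray of $T$ from $o$ to infinity. At a pinch point $p_k\ne o$, one edge of this ray lies in the filled bubble and the other does not. These two edges belong to different blocks.

Fix $\epsilon>0$. By tightness of $H$, we can choose a bounded number of deterministic times such that, with probability at least $1-\epsilon$, each $V(t)$ with $|t|\le t_0N$ lies within $T$-distance $\epsilon\sqrt N$ of the vertex at one of them. By translation invariance, the density statement holds at all the chosen times at once. So with probability $1-\epsilon-o(1)$, no such $V(t)$ has the first $3\epsilon\sqrt N$ edges of its ray in one block. A block contains the $T$-path between any two of its vertices. Hence the maximum in the theorem is at most $6\epsilon\sqrt N+2$ on this event.
\end{proof}

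\section{Graph distances}\label{sec:GHP}

We first bound the distance between consecutive pinch points.

\begin{lemma}\label{lem:tail}
There is $c_0>0$ such that, for $q$ close to $4$ and all $t\ge1$,
\[
\P(d_T(o,p_1)>t)\lesssim\xi^2e^{-c_0t/\xi}.
\]
\end{lemma}

\begin{proof}
Say that two matched pairs cross if they interlace. The \textbf{core} of a nonempty reducible word is the connected component, under crossing, of the pair containing its first letter. The word is obtained from its core by inserting an arbitrary reducible word after each letter. Let $b_n$ be the probability that $X(1,n)$ is its own core, let $b_0=1$, and put $P(x)=\sum b_nx^n$. Then $R=P(zR)$.

By the last claim of Lemma~\ref{lem:susc}, the map $\kappa\mapsto zR$ has a holomorphic inverse on a disc of radius $\asymp1/\xi$ around $R(1)$. So $P$ extends to a bounded holomorphic function on this disc. By Pringsheim's theorem, $b_nR(1)^n\lesssim e^{-2c_0n/\xi}$ for some $c_0>0$.

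The word $X(I_1)$ has no insertion after the last letter of its core. The origin lies in one of the other slots, between two reducible words. So the core has $n$ letters with probability $(n-1)b_nR(1)^n$. Finally, $d_T(o,p_1)$ is the number of hamburgers made in $I_1$ before time $0$ and removed at or after time $0$. All of these are letters of the core.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GHP}]
Let $p_k(t)$ be the pinch points around time $t$, with $p_0(t)=V(t)$. Both $d_T$ and $d_M$ are additive along this sequence. By Lemma~\ref{lem:renewal}, the pairs of increments are i.i.d., and we have $d_M\le d_T$. Both increments equal $1$ when $X_{t-1}X_t=\la\lA$, which has probability bounded below. With Lemma~\ref{lem:tail}, this gives $\fa\lesssim\xi\log\xi$.

Fix $t_0$ and a large $t_1$. With probability tending to one, the following statements hold for all $|t|\le t_0N$ and $k\le t_1\sqrt N$.
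\begin{itemize}
\item By Lemma~\ref{lem:tail}, $d_T(p_k(t),p_{k+1}(t))\le\xi\log^2N$.
\item By a binomial tail bound, $d_T(V(t),p_{\lfloor t_1\sqrt N\rfloor}(t))\gtrsim t_1\sqrt N$.
\item The increments of $\fa d_M-d_T$ are centered. By Hoeffding's inequality, applied after truncation at the level in the first item,
\[
|(\fa d_M-d_T)(V(t),p_k(t))|\le\fa\,\xi N^{1/4}\log^3N .
\]
\end{itemize}
The last bound is $o(\sqrt N)$, because $\xi\le N^{1/9}$.

Let $|s|,|t|\le t_0N$, and consider the vertex where the rays of $T$ from $V(s)$ and $V(t)$ meet. Let $x$ be the last of the $p_k(s)$ strictly before this vertex, or $V(s)$ if there is none. Define $y$ in the same way for $t$. With probability close to one when $t_1$ is large, all these indices are at most $t_1\sqrt N$, by the second item and the tightness of $H$. Every path from $V(s)$ to $V(t)$ visits $x$ and $y$, and $d_M(x,y)\le d_T(x,y)\le2\xi\log^2N$. Therefore
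\begin{equation}\label{eq:compare}
N^{-1/2}\max_{|s|,|t|\le t_0N}|(\fa d_M-d_T)(V(s),V(t))|\to0\qquad\text{in probability.}
\end{equation}

These time windows also contain the metric balls. The $d_M$-ball of radius $r\sqrt N/\fa$ around $o$ lies in the first filled bubble with $\fa d_M(o,p_k)>r\sqrt N$. With probability tending to one, this bubble has $d_T(o,p_k)\le(r+1)\sqrt N$. Since $H\ge-d_T(o,p_k)$ on $I_k$, the ratio $|I_k|/N$ is tight.

By Theorem~\ref{thm:walk}, $H_{Nt}/\sqrt N$ converges to $\mathsf S_t/2$. The measure $\deg$ is the image of the counting measure under $V$. As in \cite[Section 3.2]{Fen23}, it follows that $(T,d_T/\sqrt N,\deg/N,o)$ converges to the infinite CRT. By \eqref{eq:compare} and the containment of balls, the identity correspondence between $T$ and $M$ has distortion tending to zero on every ball. It also preserves the root and the measure. Hence $M$ has the same local GHP limit.
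\end{proof}

\begin{thebibliography}{DGHMT21}
\bibitem[AHPS23]{AHPS23} J.~Aru, N.~Holden, E.~Powell and X.~Sun. Brownian half-plane excursion and critical Liouville quantum gravity. \emph{J. Lond. Math. Soc.} 107, 2023.
\bibitem[BD25]{BD25} N.~Berestycki and W.~Da Silva. The self-dual point of Fortuin--Kasteleyn planar maps is critical. arXiv:2512.05867.
\bibitem[BLR17]{BLR17} N.~Berestycki, B.~Laslier and G.~Ray. Critical exponents on Fortuin--Kasteleyn weighted planar maps. \emph{Comm. Math. Phys.} 355, 2017.
\bibitem[Che17]{Che17} L.~Chen. Basic properties of the infinite critical-FK random map. \emph{Ann. Inst. Henri Poincar\'e D} 4, 2017.
\bibitem[Dav97]{Dav97} F.~David. A scenario for the $c>1$ barrier in non-critical bosonic strings. \emph{Nuclear Phys. B} 487, 1997.
\bibitem[DGHMT21]{DGHMT21} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu and V.~Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.
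\bibitem[DHPW25]{DHPW25} W.~Da Silva, X.~Hu, E.~Powell and M.~D.~Wong. Scaling limits of critical FK-decorated random planar maps with $q=4$. arXiv:2511.21480.
\bibitem[DK97]{DK97} B.~Durhuus and C.~Kristjansen. Phase structure of the $O(n)$ model on a random lattice for $n>2$. \emph{Nuclear Phys. B} 483, 1997.
\bibitem[DMS21]{DMS21} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.
\bibitem[EK96]{EK96} B.~Eynard and C.~Kristjansen. More on the exact solution of the $O(n)$ model on a random lattice and an investigation of the case $|n|>2$. \emph{Nuclear Phys. B} 466, 1996.
\bibitem[EZ23]{EZ23} A.~Elvey Price and P.~Zinn-Justin. The six-vertex model on random planar maps revisited. \emph{J. Combin. Theory Ser. A} 196, 2023.
\bibitem[Fen23]{Fen23} Y.~Feng. Triviality of critical Fortuin-Kasteleyn decorated planar maps for $q>4$. arXiv:2311.06235.
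\bibitem[Kal02]{Kal02} O.~Kallenberg. \emph{Foundations of Modern Probability}, second edition. Springer, 2002.
\bibitem[LG99]{LG99} J.-F.~Le Gall. \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, 1999.
\bibitem[Ope26]{Ope26} OpenAI. Metric-measure limits of subcritical FK and spanning-tree planar maps; The critical Liouville quantum sphere and geometric limits of FK maps at $q=4$; Brownian continuum random tree limits of finite Fortuin--Kasteleyn maps above four. Three preprints, github.com/openai/math, 2026.
\bibitem[She16]{She16} S.~Sheffield. Quantum gravity and inventory accumulation. \emph{Ann. Probab.} 44, 2016.
\bibitem[WW27]{WW} E.~T.~Whittaker and G.~N.~Watson. \emph{A Course of Modern Analysis}, fourth edition. Cambridge University Press, 1927.
\end{thebibliography}

\end{document}
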